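\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{staa}{Standing Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\poly}{\mathrm{Poly}}
\newcommand{\phd}{\mathrm{PHD}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\teich}{\operatorname{Teich}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}

\begin{document}

\title[Cusps are dense]{Cusps are dense in the boundary\\ of the principal hyperbolic domain}
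\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen conjectured that geometrically finite polynomials with a
parabolic cycle, called cusps, are dense in the boundary of the
hyperbolic component containing $z^d$. We prove this in every degree.
We also show that geometrically finite polynomials are dense in the
boundary of every hyperbolic component of the connectedness locus.
Both results come from a description of an open dense part of the
boundary: there, either one multiplier reaches the unit circle or
exactly one critical point leaves the attracting basins.
\end{abstract}

\maketitle

\section*{Introduction}

Invariant laminations give a model of the Mandelbrot set \cite{thu85},
and much work has gone into similar models in higher degree. Blokh,
Oversteegen, Ptacek and Timorin \cite{bopt17} parameterized cubic
laminations with a given critical leaf by a lamination of the disk, and
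a global model of the cubic connectedness locus is built in
\cite{botw}. A lamination describes a Julia set faithfully only when
that set is locally connected. One therefore wants to know how much of
the parameter space can be seen through polynomials with tame dynamics.

The first place to ask this is the boundary of the \emph{principal
hyperbolic domain} $\phd_d$, the hyperbolic component containing $z^d$.
A polynomial is \emph{geometrically finite} if every critical point in
its Julia set has a finite orbit. If it also has a parabolic cycle, it
is a \emph{cusp}. The boundary of $\phd_2$ is the main cardioid, and
cusps are plainly dense in it. McMullen proved that cusps are dense in
the boundary of a Bers slice \cite{mcm91}, and he conjectured
\cite{mcm94a} that they are dense in $\partial\phd_d$ for every $d$.
Montel's theorem gives parabolic cycles and preperiodic critical points
\emph{near} any point of $\partial\phd_d$. The difficulty is to find
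such parameters \emph{on} the boundary, and to control all critical
points at once.

Boundaries of hyperbolic components are well understood in the
one-dimensional cubic slices with a periodic critical point
\cite{roe07,wan21}; see \cite{wan26} for their laminations. The closure
of $\phd_3$ lies in the Main Cubioid \cite{bopt14}. In arbitrary degree,
Luo \cite{luo} classified the geometrically finite polynomials in
$\partial\phd_d$ combinatorially, and showed that $\ol{\phd_d}$ is not a
manifold with boundary for $d\ge 4$. The closest result to ours is due
to Cao, Wang and Yin \cite{cwy1,cwy2}. They study the part of
$\partial\phd_d$ on which the fixed point stays attracting, and they
prove that cusps are dense in a subset of $\partial\phd_d$ of full
Hausdorff dimension. We know of no earlier proof of the full conjecture.

In this paper we prove McMullen's conjecture in all degrees. We also
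prove that geometrically finite polynomials are dense in the boundary of
\emph{every} bounded hyperbolic component $\Hc$ of polynomials. We do not
describe all points of the boundary. In particular, we do not decide
whether $\ol{\phd_3}$ equals the Main Cubioid.

Here is the plan of the paper, with an outline of the arguments.

Section~\ref{s:prelim} lists the known results that we use. The deepest
are the theorem of Roesch and Yin on Jordan Fatou components and the
theorem of Kozlovski and van Strien on invariant line fields. We then
single out a dense set of \emph{regular} points of $\partial\Hc$. The
main results are stated in Section~\ref{s:main}.

In Section~\ref{s:preper} we consider a critical point that leaves an
attracting basin along $\partial\Hc$. We move the parameter inside $\Hc$
so that the critical orbit travels along a binary tree of pullbacks. An
orbit visits a compact subset of the punctured basin a bounded number of
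times, so the parameter sets that correspond to the edges of the tree
have summable areas. As the tree branches, some infinite route is short
in the parameter space. This produces a complex hypersurface in
$\partial\Hc$ on which the critical point is preperiodic. The tree
resembles the geometric coding trees of \cite{pz94}, and the estimate is
of the classical length--area type.

In Section~\ref{s:hyper} we count dimensions on such a hypersurface and
conclude that all other critical points remain attracted.

Section~\ref{s:wall} treats the case in which $\partial\Hc$ is locally
the set where one multiplier has modulus one. Following an idea of
Yoccoz \cite{yoc95}, we regard the linearizing coordinate of a critical
point as a function of the multiplier and study its boundary values.

Finally, in Section~\ref{s:cusps} we pass from preperiodic critical
points to parabolic cycles.

\section{Preliminaries}\label{s:prelim}

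Let $\poly_d\cong\C^{d-1}$ be the space of monic centered polynomials of
degree $d\ge 2$, and let $\Cc_d$ be its connectedness locus. We write
$K(f)$ and $J(f)$ for the filled Julia set and the Julia set. Critical
points and cycles are always taken in $\C$, and superattracting cycles
count as attracting. A critical point is \emph{attracted} if its orbit
converges to an attracting cycle. Throughout the paper $\Hc$ is a
\emph{bounded hyperbolic component}, i.e., a component of the set of
polynomials all of whose critical points are attracted.

\subsection{Known Results}\label{ss:known}

We use the following standard facts freely
\cite{mil06,mcm94b,gm93}.

\begin{enumerate}
\item A connected holomorphic family in $\Cc_d$ is $J$-stable. If one of
its members is hyperbolic, then all are. In particular, all members of
$\Hc$ have the same periods of attracting cycles, the same preperiods of
critical Fatou components, and the same landing pattern of periodic
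external rays.

\item The set $\{(f,z): z\in K(f)\}$ is closed. A compact subset of an
attracting basin stays in the basin when $f$ is perturbed.

\item For $f\in\Cc_d$, every periodic ray lands at a repelling or
parabolic periodic point, and every repelling periodic point is the
landing point of a periodic ray. A periodic ray that lands at a
repelling point depends continuously on $f$, together with its landing
point.
\end{enumerate}

\begin{thm}[\cite{ry22}]\label{t:jordan}
A bounded Fatou component of a polynomial that lies in an attracting
basin is a Jordan domain.
\end{thm}

Thus, if such a component $U$ satisfies $f^m(U)=U$, then $f^m|_{\ol U}$
is conjugate to a Blaschke product of some degree $\delta\ge2$ on the
closed disk, and $f^m|_{\partial U}$ is conjugate to $z\mapsto z^\delta$
on the circle. The map $f^m:\ol U\to\ol U$ is open. Hence, if
$x\in\partial U$ is not critical for $f^m$, the local inverse of $f^m$
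that sends $f^m(x)$ to $x$ sends nearby points of $U$ into $U$.

\begin{thm}[\cite{kvs09}, see also \cite{cdkvs}]\label{t:nilf}
If $f\in\Cc_d$ has no neutral cycles and is not infinitely
renormalizable, then $J(f)$ carries no invariant line field.
\end{thm}

An infinitely renormalizable polynomial has a critical point that lies
in small filled Julia sets of arbitrarily large periods. Such a critical
point has an infinite orbit, and the small filled Julia sets of large
period contain only repelling periodic points. This is all that we need
to know about infinite renormalization.

\begin{thm}[\cite{ms98}, Sections 6 and 7]\label{t:teich}
Let $Y$ be a complex submanifold of $\poly_d$. There is an open dense set
of $f\in Y$ such that all nearby members of $Y$ are conjugate to $f$ by
a holomorphic motion of the sphere. For such $f$ we have
$\dim Y\le\dim\teich(f)$. If $f\in\Cc_d$ has no neutral cycles and no
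invariant line field on $J(f)$, then $\dim\teich(f)$ is at most the
number of attracted critical points of $f$.
\end{thm}

The \emph{hull} of a compact set is its union with its bounded
complementary components.

\begin{thm}[\cite{bfmot}, Section 7.5]\label{t:fixed}
Let $g$ be a polynomial with connected Julia set, and let $Z\subset J(g)$
be a non-degenerate continuum with $g(Z)=Z$. Then the hull of $Z$
contains either a non-repelling fixed point of $g$, or a repelling fixed
point such that the rays landing at it are not fixed by $g$.
\end{thm}

The next statement is a special case of \cite[Theorem B]{bopt16}.

\begin{thm}\label{t:pl}
Let $U$ be an invariant attracting Fatou component of a polynomial $g$.
If $\ol U$ contains no parabolic point and is a component of
$g^{-1}(\ol U)$, then $\ol U$ is the filled Julia set of a
polynomial-like restriction of $g$.
\end{thm}

\begin{thm}[\cite{gm93}, Section 3]\label{t:gm}
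Two distinct attracting periodic points of $f\in\Cc_d$ are separated by
the union of two periodic rays and their common landing point.
\end{thm}

\subsection{Regular Boundary Points}\label{ss:regular}

\begin{lem}\label{l:sep}
Let $V$ be a ball that meets $\partial\Hc$. Then $V\sm\partial\Hc$ is
disconnected. Hence $\partial\Hc\cap V$ is contained neither in a
countable union of proper analytic subsets of $V$, nor in a closed real
submanifold of $V$ of codimension at least two.
\end{lem}

\begin{proof}
If $V\sm\partial\Hc$ is connected, then it lies in $\Hc$, and
$V\subset\Cc_d$. Then $V$ is a $J$-stable family with hyperbolic
members, so $V\subset\Hc$, a contradiction. The second claim follows
because the sets named in it have connected dense complements in $V$.
\end{proof}

\begin{lem}\label{l:ply}
If $f\in\partial\Hc$ has an irrationally neutral cycle, then the
continuation of this cycle is attracting for all $g\in\Hc$ close to $f$.
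\end{lem}

\begin{proof}
Otherwise it is repelling for a sequence $g_j\in\Hc$ converging to $f$.
Cycles of a given period of maps from $\Hc$ have only finitely many
combinatorial rotation numbers, so we may assume that the rotation
number is the same $p/q$ for all $j$. By the Pommerenke--Levin--Yoccoz
inequality \cite{hub93}, a logarithm of the multiplier lies in a fixed
closed disk tangent to the imaginary axis at $2\pi ip/q$. The limit
multiplier has modulus one, so it equals $e^{2\pi ip/q}$, a
contradiction.
\end{proof}

Let $\nu_1(f)$ be the number of attracting cycles of $f$, let $\nu_2(f)$
be the number of attracted critical points, and let $\nu_3(f)$ be the
number of critical points in the immediate attracting basins. Critical
points are counted with multiplicity. These functions are bounded and
lower semicontinuous.

\begin{dfn}\label{d:regular}
A polynomial $f\in\partial\Hc$ is \emph{regular} if it has simple
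critical points and no parabolic cycles, and $\nu_1,\nu_2,\nu_3$ are
constant on a neighborhood of $f$ in $\partial\Hc$. A ball $V$ centered
at a regular point $f$ is \emph{adapted} if the following holds.

\noindent (V1) The critical points are simple throughout $V$. The
non-repelling cycles of $f$ continue holomorphically over $V$, and the
attracting ones stay attracting. The attracting cycles of any map from
$\Hc\cap V$ are exactly the continuations of the non-repelling cycles of
$f$.

\noindent (V2) A critical point that is attracted for $f$ is attracted
throughout $V$. If it lies in the Fatou component of an attracting
periodic point of $f$, then it does so throughout $V$.

\noindent (V3) The functions $\nu_1,\nu_2,\nu_3$ are constant on
$\partial\Hc\cap V$.
\end{dfn}

\begin{lem}\label{l:regular}
Regular points are dense in $\partial\Hc$. Every sufficiently small ball
centered at a regular point is adapted.
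\end{lem}

\begin{proof}
In a given open subset of $\partial\Hc$, choose a point at which
$\nu_1+\nu_2+\nu_3$ is maximal. By semicontinuity all three functions are
constant on $\partial\Hc$ near this point. Polynomials with a multiple
critical point or a parabolic cycle form a countable union of proper
algebraic sets, so Lemma~\ref{l:sep} gives a regular point nearby. The
last part of (V1) follows from Lemma~\ref{l:ply}, because the periods of
attracting cycles are bounded on $\Hc$. The other properties are clear.
\end{proof}

By (V2) and (V3), a critical point that is not attracted for $f$ is not
attracted for any map from $\partial\Hc\cap V$.

\section{Main Results}\label{s:main}

Our first theorem says that along most of $\partial\Hc$ hyperbolicity is
lost in one of the two simplest possible ways.

\begin{thmA}
Let $\Hc\subset\poly_d$ be a bounded hyperbolic component. There is an
open dense subset of $\partial\Hc$ each point of which has a
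neighborhood $V$ of one of the following two kinds.
\begin{enumerate}
\item There is a cycle, holomorphic over $V$, whose multiplier $\la$ has
non-vanishing differential, and $\Hc\cap V=\{|\la|<1\}$. Every
polynomial in $V$ for which $\la$ is a root of unity is a cusp.

\item The attracting cycles of maps from $\Hc\cap V$ stay attracting
throughout $V$, and every map from $\partial\Hc\cap V$ has exactly $d-2$
attracted critical points. The maps whose remaining critical point is
eventually sent to a repelling cycle are dense in $\partial\Hc\cap V$.
\end{enumerate}
\end{thmA}

\begin{thmB}
Geometrically finite polynomials are dense in the boundary of every
bounded hyperbolic component of $\poly_d$.
\end{thmB}

Connected Julia sets of geometrically finite polynomials are locally
connected \cite{ty96}. So the polynomials whose dynamics on the Julia set
is modeled exactly by a lamination are dense in $\partial\Hc$. The next
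theorem contains McMullen's conjecture.

\begin{thmC}
Suppose that all critical points of maps from a bounded hyperbolic
component $\Hc$ lie in periodic Fatou components. Then cusps are dense
in $\partial\Hc$. In particular, cusps are dense in $\partial\phd_d$ for
every $d\ge2$.
\end{thmC}

\section{Preperiodic Critical Points on the Boundary}\label{s:preper}

The following holds throughout this section.

\begin{staa}
The ball $V\subset\poly_d$ meets $\partial\Hc$, and all critical points
are simple in $V$. We write $f_a$ for the polynomial $a\in V$, and fix a
critical point $c(a)$ depending holomorphically on $a$. This point is
not attracted for any $a\in\partial\Hc\cap V$. For every
$a\in\Hc\cap V$ its orbit converges to one of finitely many cycles that
are holomorphic and attracting throughout $V$.
\end{staa}

Set $P_n(a)=f_a^n(c(a))$. The Standing Assumption has the following
consequence.
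\begin{equation}\label{e:star}
\parbox{0.8\textwidth}{If $c$ is attracted on a connected subset of $V$
that meets $\Hc$, then this subset lies in $\Hc$.}
\end{equation}

Lemma~\ref{l:hop} will be used to move the parameter.

\begin{lem}\label{l:hop}
Let $B\subset\C$ be a bounded domain with smooth boundary, and let
$S,T\subset B$ be closed disks. There is $C>0$ with the following
property. Let $F$ be holomorphic on a disk $\Ga$, let $F(a)\in S$, and
let $G$ be the component of $F^{-1}(B)$ containing $a$. If
$r=C\sqrt{\area G}$ is less than the distance from $a$ to $\partial\Ga$,
then $F(a')\in T$ for some $a'\in G$ with $|a'-a|<r$.
\end{lem}

\begin{proof}
Let $u$ be continuous on $\ol B$, harmonic on $B\sm T$, equal to $1$ on
$T$ and to $0$ on $\partial B$. Then $u\ge\omega>0$ on $S$. Choose $C$
with $\pi C^2\omega>1$. Suppose that there is no such $a'$. Then the
function equal to $u\circ F$ on $G$ and to $0$ elsewhere is subharmonic
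in the disk $|a'-a|<r$ and takes values in $[0,1]$. The mean value
inequality gives $\omega\le\area G/(\pi r^2)=1/(\pi C^2)$, a
contradiction.
\end{proof}

\begin{lem}\label{l:horse}
Let $U$ be a periodic attracting Fatou component of $f\in\Cc_d$. Then
there are a disk $D$, an integer $N\ge1$, two branches $\psi_0,\psi_1$
of $f^{-N}$ univalent near $\ol D$, and a point $o$ such that:
\begin{enumerate}
\item $\ol D$ contains no attracting periodic point;
\item $\psi_0(\ol D)$ and $\psi_1(\ol D)$ are disjoint subsets of $D$;
\item $o$, $\psi_0(o)$ and $\psi_1(o)$ lie in one component of $U\cap D$.
\end{enumerate}
\end{lem}

\begin{proof}
There are infinitely many periodic points on $\partial U$. Choose one of
them, $x$, that is repelling and belongs to no critical orbit. Let $h$
be an iterate of $f$ that fixes $x$ and $U$, and let $\chi$ be its local
inverse at $x$. Take a small disk $D$ centered at $x$ near whose closure
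$\chi$ is a contraction. Since $U$ is a Jordan domain, there is a smaller
concentric disk $D^*$ such that $U\cap D^*$ lies in one component of
$U\cap D$ and $\chi(U\cap D^*)\subset U\cap D^*$.

Choose $x'\in\partial U\cap D^*$ with $x'\ne x$ and $h^l(x')=x$ for some
$l$. By the choice of $x$, there is a local inverse $\chi'$ of $h^l$ with
$\chi'(x)=x'$. It sends points of $U$ close to $x$ into $U$. For large
$j$, the maps $\psi_0=\chi^{j+l}$ and $\psi_1=\chi'\circ\chi^j$ and any
point $o\in U\cap D^*$ have the required properties.
\end{proof}

\begin{prop}\label{p:preper}
Under the Standing Assumption the following claims hold.
\begin{enumerate}
\item There are a disk $\Ga\subset V$ in a complex line, a component
$\Om$ of $\Hc\cap\Ga$, and a parameter $a_*\in\partial\Om\cap\Ga$ for
which $c$ is eventually mapped to a repelling cycle.
\item The set $\partial\Hc\cap V$ contains a complex submanifold of
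dimension $d-2$ on which $P_{k+l}=P_k$ for some $k\ge0$, $l\ge 1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the set-up.} Take a complex line $L$ that meets both
$\Hc\cap V$ and $\partial\Hc\cap V$. There is a sequence
$a_j\in\Hc\cap L$ converging to some $a_0\in\partial\Hc\cap V$. Write
$f=f_{a_0}$. We may assume that, for all $j$, the point $c(a_j)$ is
attracted to the continuation of the same attracting cycle of $f$. Below
we call these simply the cycle and the basin.

Let $E$ be an open neighborhood of the cycle such that $\ol E$ is a
compact subset of the basin and $f(\ol E)\subset E$. The orbit of
$c(a_0)$ avoids $\ol E$. Hence the last time $n_j$ with
$P_{n_j}(a_j)\notin E$ tends to infinity. We may assume that
$P_{n_j}(a_j)\to z$. Then $z\notin E$ and $f(z)\in\ol E$, so $z$ is in
the basin but not in the cycle.

Apply Lemma~\ref{l:horse} to a periodic component $U$ of the basin.
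Choose a smoothly bounded domain $B$ with $\ol B\subset U\cap D$ that
contains $o$, $\psi_0(o)$ and $\psi_1(o)$. Choose closed disks
$S,T_0,T_1\subset B$ centered at these points, with $T_i$ contained in
the interior of $\psi_i(S)$.

Let $U'$ be the Fatou component containing $z$. Choose $s\ge0$ and
$z'\in U'$ with $f^s(z')=o$. Let $B'$ be a smoothly bounded domain that
contains $z$ and $z'$, and whose closure lies in $U'$ and avoids the
cycle. Choose closed disks $S',T'\subset B'$ centered at $z,z'$, with
$f^s(T')$ contained in the interior of $S$. Let $C$ be the largest of the
constants of Lemma~\ref{l:hop} for $(B,S,T_0)$, $(B,S,T_1)$ and
$(B',S',T')$.

All this persists in a small ball $V_0\subset V$ centered at $a_0$.
Namely, for $a\in V_0$ the branches $\psi_{0,a},\psi_{1,a}$ of $f_a^{-N}$
depend holomorphically on $a$ and send $\ol D$ into two fixed disjoint
compact subsets of $D$. We have $T_i\subset\psi_{i,a}(S)$ and
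$f_a^s(T')\subset S$, and $\ol B\cup\ol{B'}$ lies in the basin for $f_a$.
Moreover, a fixed iterate of $f_a$ sends $\ol B\cup\ol{B'}$ into a
forward invariant neighborhood of the cycle disjoint from this set. So
there is $M$ such that every orbit of $f_a$ visits $B\cup B'$ at most $M$
times.

Put $\Ga=L\cap V_0$. Until Step 4 we regard the $P_n$ as functions on
$\Ga$. Then $\sum_m\area P_m^{-1}(B\cup B')\le M\area\Ga$, and therefore
\begin{equation}\label{e:tail}
\eps_n=\sum_{m\ge n}\area P_m^{-1}(B\cup B')\to 0
\qquad\text{as } n\to\infty.
\end{equation}

\emph{Step 2: a short route.} Fix $j$ so large that
$P_{n_j}(a_j)\in S'$ and $|a_j-a_0|+3C\sqrt{\eps_{n_j}}$ is less than
half the radius of $\Ga$. Let $\Om$ be the component of $\Hc\cap\Ga$
containing $a_j$. By Lemma~\ref{l:hop} and \eqref{e:star} there is
$b_0\in\Om$ with $|b_0-a_j|\le C\sqrt{\eps_{n_j}}$ and
$P_{n_j}(b_0)\in T'$. Put $n=n_j+s$. Then $P_n(b_0)\in S$.

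For a word $v=v_1\dots v_k$ in the letters $0,1$, set
\[
\psi_{v,a}=\psi_{v_1,a}\circ\dots\circ\psi_{v_k,a},\qquad
G_v=\{a\in\Ga: P_n(a)\in\psi_{v,a}(B)\}.
\]
The set $G_v$ is open. It is also closed in $P_{n+kN}^{-1}(B)$, where it
is given by the equation $P_n(a)=\psi_{v,a}(P_{n+kN}(a))$. So it is a
union of components of $P_{n+kN}^{-1}(B)$. The sets $G_v$ for distinct
words of length $k$ are disjoint. By the Cauchy--Schwarz inequality,
\[
\sum_{k\ge0}2^{-k}\sum_{|v|=k}\sqrt{\area G_v}
\le\sum_{k\ge0}2^{-k/2}\sqrt{\area P_{n+kN}^{-1}(B)}\le\sqrt{2\eps_n}.
\]
Write $w|k$ for the initial part of length $k$ of an infinite word $w$.
The left side is the mean of $\sum_k\sqrt{\area G_{w|k}}$ over all
infinite words. Hence there is a word $w$ with
\begin{equation}\label{e:short}
\sum_{k\ge 0}\sqrt{\area G_{w|k}}\le\sqrt{2\eps_n}.
\end{equation}

We construct $b_k\in\Om$ with $P_n(b_k)\in\psi_{w|k,b_k}(S)$. Given
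$b_k$, apply Lemma~\ref{l:hop} to $F=P_{n+kN}$. We get a point $b_{k+1}$
in the component of $G_{w|k}$ containing $b_k$ such that
\[
P_{n+kN}(b_{k+1})\in T_{w_{k+1}},\qquad
|b_{k+1}-b_k|\le C\sqrt{\area G_{w|k}}.
\]
Then $P_n(b_{k+1})\in\psi_{w|k+1,b_{k+1}}(S)$, and $b_{k+1}\in\Om$ by
\eqref{e:star}. By \eqref{e:short} and the choice of $j$, the distance
condition of Lemma~\ref{l:hop} holds at every step, and the points $b_k$
converge to some $b_\infty\in\Ga$.

\emph{Step 3: proof of (1).} The branches $\psi_{i,a}$ contract the
hyperbolic metric of $D$ uniformly. So the sets $\psi_{w|k,a}(\ol D)$
shrink, uniformly in $a\in V_0$, to a point $\xi(a)\in J(f_a)$ that
depends holomorphically on $a$. We have $P_n(b_\infty)=\xi(b_\infty)$,
while $P_n\ne\xi$ on $\Om$. Choose a closed disk $\Ga'\subset\Ga$
centered at $b_\infty$ such that $P_n\ne\xi$ on $\partial\Ga'$. Fix $k$
so large that $b_k$ is in the interior of $\Ga'$ and, with $v=w|k$,
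\begin{equation}\label{e:bdry}
P_n(a)\notin\psi_{v,a}(\ol D)\qquad\text{for all } a\in\partial\Ga'.
\end{equation}
If a word $v'$ extends $v$, then by \eqref{e:bdry} every component of
$G_{v'}$ that meets $\Ga'$ lies in $\Ga'$. The map $P_{n+|v'|N}$ sends
such a component properly onto $B$. So, starting from $b_k$, we can
continue the construction of Step~2 along the word $v000\dots$ without
leaving $\Ga'$. We obtain $b'_i\in\Om\cap\Ga'$ and $z_i\in S$ with
\[
P_n(b'_i)=\psi_{v0^i,b'_i}(z_i).
\]
Let $x(a)$ be the fixed point of $\psi_{0,a}$. It is a repelling periodic
point of $f_a$. Set $\xi_*(a)=\psi_{v,a}(x(a))$. Any limit point $a_*$ of
the sequence $b'_i$ satisfies $P_n(a_*)=\xi_*(a_*)$. This proves (1).

\emph{Step 4: proof of (2).} The holomorphic functions
$F_i(a)=P_n(a)-\psi_{v0^i,a}(z_i)$ converge uniformly on $V_0$ to
$F=P_n-\xi_*$. Use affine coordinates in which $L=\C\times\{0\}$. By
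\eqref{e:bdry} there is a ball $W\subset\C^{d-2}$ centered at $0$ such
that $\Ga'\times W\subset V_0$ and $|F|$ is bounded away from zero on
$\partial\Ga'\times W$. For large $i$, the zero set of $F_i$ in
$\Ga'\times W$ is a finite branched cover of $W$. An irreducible
component of it that contains $b'_i$ is connected and projects onto $W$.
The point $c$ is attracted on this component, so by \eqref{e:star} the
component lies in $\Hc$.

Letting $i\to\infty$, we see that over each point of $W$ there is a zero
of $F$ in $\ol\Hc$. Over some smaller ball the zero set of $F$ is a
finite union of holomorphic graphs. By Baire's theorem, an open part of
one of these graphs lies in $\ol\Hc$. On it $c$ is mapped to the
repelling point $x$ by a fixed iterate, so it lies in $\partial\Hc$.
\end{proof}

\section{Hypersurfaces in the Boundary}\label{s:hyper}

In this section $Y\subset\poly_d$ is a complex submanifold of dimension
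$d-2$ on which the critical points are simple and a marked critical
point $c$ satisfies a fixed relation $f^{k+l}(c)=f^k(c)$. The first lemma
uses a familiar cutting argument, cf.\ \cite{df08}.

\begin{lem}\label{l:noneutral}
Let $m\ge1$ and $|\la_0|=1$. There is no non-empty open subset of $Y$ on
which $f^m$ always has a fixed point of multiplier $\la_0$.
\end{lem}

\begin{proof}
Work in the affine space of polynomials with marked critical points
$c_1,\dots,c_{d-1}$. A small open subset of $Y$ lifts to an open subset
of an irreducible algebraic hypersurface on which one marked point is
preperiodic. Having a fixed point of $f^m$ with multiplier $\la_0$ is a
Zariski closed condition. So it suffices to find a postcritically finite
polynomial on this hypersurface, since such a polynomial has no neutral
cycles.

We show by induction on $e$ that an irreducible variety $A$ of dimension
$e$, on which $d-1-e$ marked points are persistently preperiodic,
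contains a postcritically finite polynomial. For $e=0$ this is trivial.
Let $e>0$, and take an irreducible algebraic curve in $A$. The maximum of
the escape rates of the critical points is a proper function
\cite{bh88}. Hence the escape rate of some $c_i$ is unbounded on the
curve. Suppose that the orbit of $c_i$ forms a normal family on the
normalization of the curve. Then $c_i$ escapes everywhere, and its escape
rate is a non-constant positive harmonic function on a compact surface
with finitely many punctures, which is impossible. So the family is not
normal, and by Montel's theorem $c_i$ is preperiodic at some point of
$A$. This relation defines a non-empty proper subvariety of $A$. Its
irreducible components have dimension $e-1$, and the induction hypothesis
applies to them.
\end{proof}

\begin{lem}\label{l:finren}
A polynomial $f\in\partial\Hc$ without neutral cycles is not infinitely
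renormalizable.
\end{lem}

\begin{proof}
Let $K'$ be the connected filled Julia set of a polynomial-like
restriction of $f^s$ with only repelling cycles. Then $K'\subset J(f)$,
and $K'$ does not separate the plane. By the remark after
Theorem~\ref{t:nilf}, it suffices to show that every critical point
$c'\in K'$ of $f$ has a finite orbit.

Take $g_j\in\Hc$ converging to $f$, with critical points $c_j\to c'$.
There is a multiple $\ell$ of $s$ such that, for all $j$, the point
$g_j^\ell(c_j)$ lies in a Fatou component $U_j$ with
$g_j^\ell(U_j)=U_j$. We may assume that $\ol{U_j}$ converges in the
Hausdorff metric to a continuum $X_0\subset K(f)$. Then
$f^\ell(X_0)=X_0$ and $f^\ell(c')\in X_0$. Let $X$ be the hull of $X_0$,
so that $f^\ell(X)\subset X$. All bounded Fatou components of $f$ lie in
attracting basins. Hence such a component is contained in $X_0$ as soon
as it meets $X_0$, and the same is true of $X$.

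We claim that $X\cap K'$ is connected. Otherwise, by Janiszewski's
theorem, $X\cup K'$ has a bounded complementary component. It lies in
the interior of $K(f)$, and by the above it is a whole Fatou component
$U'$. Since $U'\not\subset X$, the Jordan curve $\partial U'$ is not
contained in $X$. So $K'$ contains an arc of $\partial U'$. A high iterate
of $f^s$ maps this arc onto the boundary of a periodic Fatou component.
Then $K'$ separates the plane, a contradiction.

Thus $Z=\bigcap_{n\ge0}f^{n\ell}(X\cap K')$ is a continuum or a point,
and $f^\ell(Z)=Z$. If $Z$ is a point, then the $f^\ell$-orbit of $c'$
converges to a repelling fixed point, so it is finite.

Suppose that $Z$ is non-degenerate. Its hull lies in $X\cap K'$. By
Theorem~\ref{t:fixed} the hull contains a repelling fixed point $y$ of
$f^\ell$ at which the rays are not fixed. We have $y\in X_0$, because
$X\sm X_0$ lies in the Fatou set. The rays landing at $y$ cut the plane
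into open sectors, and near $y$ the map $f^\ell$ sends each sector into a
different one. So the invariant continuum $X_0$ meets two sectors. The
rays and their landing point persist under perturbation. Hence for large
$j$ the Fatou component $U_j$ meets two sectors bounded by rays of $g_j$,
which is impossible.
\end{proof}

\begin{prop}\label{p:count}
If $Y\subset\partial\Hc$, then $Y$ contains a polynomial with no neutral
cycles and with $d-2$ attracted critical points.
\end{prop}

\begin{proof}
Choose $f\in Y$ in the open dense set given by Theorem~\ref{t:teich}. A
neutral cycle of $f$ would move holomorphically and stay neutral, since a
topological conjugacy preserves attracting and repelling cycles. Its
multiplier would then be constant, contrary to Lemma~\ref{l:noneutral}.
So $f$ has no neutral cycles. By Lemma~\ref{l:finren} and
Theorem~\ref{t:nilf}, there is no invariant line field on $J(f)$. By
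Theorem~\ref{t:teich} at least $\dim Y=d-2$ critical points are
attracted. As $f$ is not hyperbolic, the number is exactly $d-2$.
\end{proof}

\section{Boundaries Defined by a Multiplier}\label{s:wall}

The next proposition concerns an arbitrary marked point in a
one-parameter family.

\begin{prop}\label{p:half}
Let $g_\la(z)=\la z+O(z^2)$ be a holomorphic family of polynomials of a
fixed degree at least two, defined for $\la$ near a root of unity
$\la_0$. Let $z_0(\la)$ be holomorphic near $\la_0$, and suppose that
$g_\la^n(z_0(\la))\to0$ whenever $|\la|<1$. Then $z_0(\la_0)$ either has
a finite orbit or lies in the interior of $K(g_{\la_0})$.
\end{prop}

\begin{proof}
Write $\la=\la_0e^\tau$ and $t=-\operatorname{Re}\tau$, so that
$|\la|=e^{-t}$. Let $H_r$ be the half-disk $\{|\tau|<r,\ t>0\}$. Fix
$h\le1/2$ such that everything is defined near $\ol{H_{2h}}$. The
functions $z_n=g_\la^n(z_0)$ are bounded on $\ol{H_{2h}}$ by a constant
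$R\ge1$ independent of $n$.

\emph{Step 1: the time needed to approach $0$.} On a closed disk
$I\subset H_{2h}\sm\ol{H_h}$ the functions $z_n$ tend to $0$ uniformly at
an exponential rate. On $\ol{H_h}$ the harmonic measure of $\partial I$
in $H_{2h}\sm I$ is at least a constant times $t$. By the two constants
theorem, there are $C_1,\kappa_1>0$ with
\begin{equation}\label{e:decay}
|z_n|\le C_1e^{-\kappa_1tn}\qquad\text{on }\ol{H_h}.
\end{equation}

\emph{Step 2: an expansion of $z_n$.} For $\tau\in H_{2h}$ let
$\phi=\lim\la^{-n}g_\la^n$ be the Koenigs function on the basin of $0$.
There is $\kappa\in(0,1)$, independent of $\tau$, such that
\[
|g_\la(z)|\le e^{-t/2}|z|,\qquad |\phi(z)/z-1|\le\tfrac1{10}
\qquad\text{for } |z|\le\kappa t.
\]
Indeed, $g_\la(z)/(\la z)=1+O(|z|)$. This gives the first inequality.
Also, $\phi(z)/z$ is the product of these factors along the orbit of $z$,
and the sum of the moduli of the points of this orbit is at most
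$3\kappa$. By Rouch\'e's theorem $\phi$ has an inverse
$\sum_{j\ge1}\alpha_jw^j$ on the disk $|w|<0.9\kappa t$. It is bounded by
$1$ and sends $\phi(z)$ to $z$ when $|z|\le\kappa t/4$.

The functions $\beta_j=\alpha_j\,\phi(z_0)^j$ are holomorphic on
$H_{2h}$. Let $N=N(\tau)$ be the least $n$ with $|z_n|\le\kappa t/4$.
Then $|\la^N\phi(z_0)|\le0.45\kappa t$, and Cauchy's estimates give
\begin{equation}\label{e:expand}
|\beta_j|\le 2^{-j}e^{jNt},\qquad
z_n=\sum_{j\ge1}\beta_j\la^{jn}\quad\text{for } n\ge N.
\end{equation}
By \eqref{e:decay} there is an integer $A\ge1$ such that
$e^{Nt}\le At^{-A}$ at all points of $\ol{H_h}$ with $t>0$. The boundary
of $H_h$ consists of a diameter, on which $|\la|=1$, and a semicircle, on
which $|\tau^2+h^2|=2ht$. So for small $\eps>0$ the function
$\Theta=\eps(\tau^2+h^2)^A$ satisfies
\[
|\Theta|\le1\ \text{ on }\ol{H_h},\qquad
|\Theta|\,e^{Nt}\le1\ \text{ on the open semicircle.}
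\]

\emph{Step 3: boundary values of $\beta_j$.} We prove by induction on $j$
that $\Theta^j\beta_j$ is bounded on $H_h$, and that $|\beta_j|\le R$
almost everywhere on the diameter. Put
\[
F_n=\la^{-jn}z_n-\sum_{i<j}\beta_i\la^{(i-j)n}.
\]
By \eqref{e:expand}, $F_n\to\beta_j$ pointwise on $H_h$. By the induction
hypothesis each function $\Theta^jF_n$ is bounded on $H_h$. Let us bound
it independently of $n$.

Consider a point of the open semicircle. If $n\ge N$, then
$F_n=\sum_{i\ge j}\beta_i\la^{(i-j)n}$, and $|F_n|\le e^{jNt}$ by
\eqref{e:expand}. If $n<N$, then the definition of $F_n$ and
\eqref{e:expand} give $|F_n|\le(R+1)e^{jNt}$. Thus
$|\Theta^jF_n|\le R+1$ on the semicircle. Almost everywhere on the
diameter we have $|\Theta^jF_n|\le R+\sum_{i<j}\sup|\Theta^i\beta_i|$.

So the functions $\Theta^jF_n$ are uniformly bounded on $H_h$. It follows
that $\Theta^j\beta_j$ is bounded, and that the boundary values of
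$\Theta^jF_n$ converge to those of $\Theta^j\beta_j$ in the weak-$*$
topology of $L^\infty$. On the diameter the terms
$\Theta^j\beta_i\la^{(i-j)n}$ with $i<j$ tend weak-$*$ to zero by the
Riemann--Lebesgue lemma. Hence $\Theta^j\beta_j$ is the weak-$*$ limit of
$\Theta^j\la^{-jn}z_n$ there, and $|\Theta^j\beta_j|\le R|\Theta|^j$
almost everywhere. This completes the induction.

Let $\eta$ be the Poisson integral in $H_h$ of the function equal to
$-\log|\Theta|$ on the semicircle and to $0$ on the diameter. The
function $\log|\Theta^j\beta_j|$ is at most the Poisson integral of its
boundary values, and $\log|\Theta|$ equals its own Poisson integral. Since
$|\Theta^j\beta_j|\le1$ on the semicircle, we get
$\log|\beta_j|\le\log R+j\eta$. By reflection, $\eta\le m_0t$ on
$H_{h/2}$ for some integer $m_0$. Thus
\begin{equation}\label{e:beta}
|\beta_j|\le Re^{jm_0t}\qquad\text{on } H_{h/2},\quad j\ge 1.
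\end{equation}

\emph{Step 4: conclusion.} By \eqref{e:beta}, for $\tau\in H_{h/2}$ the
series $\Pi_\tau(\zeta)=\sum\beta_j\zeta^j$ converges in the disk
$|\zeta|<e^{-m_0t}$, and $\Pi_\tau(\la^n)$ is holomorphic in $\tau$ for
$n>m_0$. On a small disk in $H_{h/2}$ the function $N$ is bounded. By
\eqref{e:expand} and the identity theorem there is $n_1>m_0$ such that
\[
z_n=\Pi_\tau(\la^n)\qquad\text{for all } n\ge n_1,\ \tau\in H_{h/2}.
\]
We have $g_\la(\Pi_\tau(\zeta))=\Pi_\tau(\la\zeta)$. Hence the image of
$\Pi_\tau$ lies in the basin of $0$. Moreover, $\Pi_\tau$ is either
identically zero or univalent near $0$, and in the second case the same
equation shows that it is univalent in the whole disk.

Let $\la_0^q=1$, $n=n_1$ and $\tau=-t$. The points $\la^n$ and
$\la^{n+q}$ lie on one radius of the disk $|\zeta|<e^{-m_0t}$. The
hyperbolic distance between them is
\[
\log\frac{\tanh((n+q-m_0)t/2)}{\tanh((n-m_0)t/2)}\le\log(1+q).
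\]
By Koebe's theorem there is $\rho>0$, depending only on $q$, such that
the disk of radius $\rho|z_{n+q}-z_n|$ centered at $z_n$ lies in
$K(g_\la)$. Letting $t\to0$, we get the same for $\la=\la_0$. So
$z_n(\la_0)$ is either periodic or an interior point of $K(g_{\la_0})$.
\end{proof}

\noindent\emph{Proof of Theorem A.} The points of $\partial\Hc$ with a
neighborhood of kind (1) or (2) form an open subset of $\partial\Hc$. By
Lemma~\ref{l:regular}, it suffices to find such a point in any adapted
ball $V$ centered at a regular point $f$.

Suppose first that $f$ has no neutral cycles. As $f$ is not hyperbolic,
some critical point $c$ is not attracted. By (V1)--(V3) the Standing
Assumption of Section~\ref{s:preper} holds for $c$. By
Propositions~\ref{p:preper}(2) and~\ref{p:count}, some map from
$\partial\Hc\cap V$ has exactly $d-2$ attracted critical points. By (V3)
they all do. Applying Proposition~\ref{p:preper}(1) to smaller balls, we
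see that $V$ is of kind (2).

Now suppose that $f$ has $s\ge1$ neutral cycles, with multipliers
$\la_1,\dots,\la_s$. By (V1) we have $|\la_i|<1$ on $\Hc\cap V$. Since
$\nu_1$ is constant on $\partial\Hc\cap V$, we have $|\la_i|=1$ there.
Non-zero multipliers of distinct attracting cycles can be varied
independently by quasiconformal deformation \cite{ms98}. Hence the map
$(\la_1,\dots,\la_s)$ has rank $s$ outside a proper analytic subset of
$V$. By Lemma~\ref{l:sep} it has rank $s$ at some $f'\in\partial\Hc\cap
V$. Near $f'$ the set $\partial\Hc$ lies in a real submanifold of
codimension $s$, so $s=1$ by Lemma~\ref{l:sep}. Write $\la=\la_1$.

Choose a neighborhood $V'\subset V$ of $f'$ on which $d\la\ne0$ and in
which the set $\{|\la|<1\}$ is connected. This set meets $\Hc$ and avoids
$\partial\Hc$. So $\Hc\cap V'=V'\cap\{|\la|<1\}$.

Let $c$ be a critical point that is not attracted for $f$. Its orbit
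converges to the continuation of one and the same cycle for all maps in
$\Hc\cap V'$. Suppose that this is an attracting cycle of $f$. Then the
Standing Assumption holds in a ball around $f'$, and
Propositions~\ref{p:preper}(2) and~\ref{p:count} give a map in
$\partial\Hc\cap V'$ without neutral cycles. This is impossible. Thus
every critical point is either attracted throughout $V'$, or converges on
$\Hc\cap V'$ to the cycle with multiplier $\la$.

Take a map in $V'$ for which $\la$ is a root of unity, and a holomorphic
disk through it on which $\la$ is a coordinate. Apply
Proposition~\ref{p:half} to the first return map of the appropriate
point of the cycle and to each critical point of the second type. We see
that every critical point in the Julia set has a finite orbit. So the map
is a cusp, and $V'$ is of kind (1). \hfill\qed

\medskip

\noindent\emph{Proof of Theorem B.} In a neighborhood of kind (1), cusps
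are dense in $\partial\Hc$. In a neighborhood of kind (2), the maps with
one preperiodic and $d-2$ attracted critical points are dense in
$\partial\Hc$. All these maps are geometrically finite. \hfill\qed

\section{Density of Cusps}\label{s:cusps}

Assume that all critical points of maps from $\Hc$ lie in periodic Fatou
components. By the proof of Theorem A, an adapted ball centered at a
regular point with a neutral cycle contains cusps from $\partial\Hc$. It
remains to consider the other regular points. We argue by contradiction.

\begin{staa}
The ball $V$ is adapted, its center has no neutral cycles, and
$\partial\Hc\cap V$ contains no cusps.
\end{staa}

By the proof of Theorem A, one critical point $c$ is not attracted on
$\partial\Hc\cap V$, while all others are attracted throughout $V$. No
map from $\partial\Hc\cap V$ has a neutral cycle. Indeed, a parabolic
cycle would attract $c$, and the map would be a cusp. An irrationally
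neutral cycle would, by Lemma~\ref{l:ply}, give nearby maps from $\Hc$ an
extra attracting cycle, contrary to (V1).

Take $\Ga$, $\Om$ and $a_*$ from Proposition~\ref{p:preper}(1). If a
Jordan curve lies in $\Om$, then by the maximum principle the disk that
it bounds lies in $\Cc_d$, hence in $\Om$. So $\Om$ is simply connected,
and $\partial\Om$ is a non-degenerate continuum. Choose a non-degenerate
continuum $Z$ with $a_*\in Z\subset\partial\Om\cap\Ga$.

There is an attracting periodic point $p(a)$, holomorphic over $V$, whose
Fatou component $U_a$ contains $c(a)$ for all $a\in\Om$. Let $m$ be its
period.

\begin{lem}\label{l:onbd}
For every $a\in Z$ we have $c(a)\in\partial U_a$.
\end{lem}

\begin{proof}
Note that $c(a)$ is not periodic and lies in no attracting basin. Suppose
first that $c(a)$ is not on the boundary of any component from the cycle
of $U_a$. Then $\partial U_a$ contains no critical point of $f_a^m$.
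Since $\ol{U_a}$ is a Jordan disk, it is a component of
$f_a^{-m}(\ol{U_a})$. By Theorem~\ref{t:pl} it is the filled Julia set of
a polynomial-like restriction of $f_a^m$. This restriction persists for
$a'$ close to $a$. Its filled Julia set contains $U_{a'}$ and lies in a
small neighborhood of $\ol{U_a}$. Hence $c(a')\notin U_{a'}$ for all $a'$
close to $a$, which contradicts $a\in\partial\Om$.

So $c(a)\in\partial U'$ for some $U'$ from the cycle of $U_a$. If
$U'\ne U_a$, then by Theorem~\ref{t:gm} a pair of periodic rays with a
common repelling landing point separates $c(a)$ from $p(a)$. This
persists for $a'$ close to $a$, and again $c(a')\notin U_{a'}$.
\end{proof}

For a periodic angle $\alpha$ and $a\in Z$, let $y_\alpha(a)$ be the
landing point of the ray of argument $\alpha$. It is repelling and
depends continuously on $a\in Z$. Whether two such points coincide does
not depend on $a$, because $Z$ is connected and repelling periodic points
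have unique local continuations. Let $\mathcal A(a)$ be the set of
periodic angles $\alpha$ with $y_\alpha(a)\in\partial U_a$.

\begin{lem}\label{l:angles}
The set $\mathcal A(a)$ does not depend on $a\in Z$. For
$\alpha\in\mathcal A(a)$ there is a path from $p(a)$ to $y_\alpha(a)$
that lies in $U_a$ except for its endpoint. Locally this path can be
chosen to depend continuously on $a$.
\end{lem}

\begin{proof}
Let $y\in\partial U_a$ be periodic. Let $\chi$ be the local inverse at
$y$ of an iterate that fixes $y$ and $U_a$. Since $U_a$ is a Jordan
domain, there is a path $\gamma\subset U_a$ close to $y$ that joins a
point $o$ to $\chi(o)$. A path in $U_a$ from $p(a)$ to $o$, followed by
$\gamma,\chi(\gamma),\chi^2(\gamma),\dots$, converges to $y$. For $a'$
close to $a$, adjust the endpoints of the first two pieces and use the
perturbed branch $\chi$. The resulting path depends continuously on $a'$.
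It lies in the basin and starts at $p(a')$, so it lies in $U_{a'}$. In
particular, the continuation of $y$ belongs to $\partial U_{a'}$.

By (V2) and (V3), the degree $\delta$ of $f_a^m|_{U_a}$ is the same for
all $a\in Z$. So $\partial U_a$ contains exactly $\delta^n-1$ fixed
points of $f_a^{mn}$. For $a'\in Z$ close to $a$, their continuations are
therefore all the fixed points of $f_{a'}^{mn}$ on $\partial U_{a'}$.
Hence, for each $\alpha$, the condition $\alpha\in\mathcal A(a)$ is open
and closed in $Z$.
\end{proof}

\noindent\emph{Proof of Theorem C.} We bring the Standing Assumption to a
contradiction. Write $\mathcal A=\mathcal A(a)$. By
Lemmas~\ref{l:onbd} and~\ref{l:angles}, the points $c(a)$ and
$y_\alpha(a)$, $\alpha\in\mathcal A$, lie on the Jordan curve
$\partial U_a$ for all $a\in Z$. Call them the \emph{marked points}. The
point $c(a)$ differs from all the others, as it is not periodic.

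Take $\alpha,\beta\in\mathcal A$ with $y_\alpha\ne y_\beta$. The two rays
and the two paths of Lemma~\ref{l:angles} form a closed curve in the
sphere. It meets $\partial U_a$ only at $y_\alpha(a)$ and $y_\beta(a)$,
where it passes from one side of $\partial U_a$ to the other. Two other
marked points lie in different arcs of
$\partial U_a\sm\{y_\alpha(a),y_\beta(a)\}$ if and only if this curve is
homologically non-trivial in the sphere punctured at those two points.
This condition is locally constant on $Z$, hence constant.

The points $y_\alpha(a)$, $\alpha\in\mathcal A$, are all the periodic
points of $\partial U_a$, and they are dense in this curve. By the
previous paragraph, the correspondence
$y_\alpha(a_*)\mapsto y_\alpha(a)$ extends to a homeomorphism
$\partial U_{a_*}\to\partial U_a$ that sends $c(a_*)$ to $c(a)$. It
conjugates $f_{a_*}^m$ to $f_a^m$, since it does so on periodic points.

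The point $c(a_*)$ is preperiodic. Hence a relation $P_{k+l}=P_k$ with
$l\ge1$ holds on $Z$. As $Z$ is a non-degenerate continuum, it holds on
all of $\Ga$. The periodic point $P_k(a_*)$ is repelling, so $P_k(a)$ is
a repelling periodic point for all $a\in\Ga$ close to $a_*$. But $c$ is
attracted on $\Om$, and $a_*\in\partial\Om$. This contradiction shows
that every adapted ball contains a cusp from $\partial\Hc$. By
Lemma~\ref{l:regular}, cusps are dense in $\partial\Hc$.

For maps from $\phd_d$ all critical points lie in one invariant Fatou
component, so the result applies to $\Hc=\phd_d$. \hfill\qed

\begin{thebibliography}{BFMOT}

\bibitem[BFMOT]{bfmot} A.~Blokh, R.~Fokkink, J.~Mayer, L.~Oversteegen,
E.~Tymchatyn, \emph{Fixed point theorems for plane continua with
applications}, Mem. Amer. Math. Soc. \textbf{224} (2013), no.~1053.

\bibitem[BOPT14]{bopt14} A.~Blokh, L.~Oversteegen, R.~Ptacek, V.~Timorin,
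\emph{The main cubioid}, Nonlinearity \textbf{27} (2014).

\bibitem[BOPT15]{bopt17} A.~Blokh, L.~Oversteegen, R.~Ptacek, V.~Timorin,
\emph{The parameter space of cubic laminations with a fixed critical
leaf}, arXiv:1501.05568.

\bibitem[BOPT16]{bopt16} A.~Blokh, L.~Oversteegen, R.~Ptacek, V.~Timorin,
\emph{Quadratic-like dynamics of cubic polynomials}, Comm. Math. Phys.
\textbf{341} (2016).

\bibitem[BOTW]{botw} A.~Blokh, L.~Oversteegen, V.~Timorin, Yimin Wang,
\emph{A model of the cubic connectedness locus}, arXiv:2304.11516.

\bibitem[BH88]{bh88} B.~Branner, J.~Hubbard, \emph{The iteration of cubic
polynomials, Part I}, Acta Math. \textbf{160} (1988).

\bibitem[CWY1]{cwy1} J.~Cao, X.~Wang, Y.~Yin, \emph{Boundary of the
central hyperbolic component I: dynamical properties}, arXiv preprint.

\bibitem[CWY2]{cwy2} J.~Cao, X.~Wang, Y.~Yin, \emph{Boundary of the
central hyperbolic component II: boundary extension theorem}, arXiv
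preprint.

\bibitem[CDKS]{cdkvs} T.~Clark, K.~Drach, O.~Kozlovski, S.~van Strien,
\emph{The dynamics of complex box mappings}, Arnold Math. J. \textbf{8}
(2022).

\bibitem[DF08]{df08} R.~Dujardin, C.~Favre, \emph{Distribution of rational
maps with a preperiodic critical point}, Amer. J. Math. \textbf{130}
(2008).

\bibitem[GM93]{gm93} L.~Goldberg, J.~Milnor, \emph{Fixed points of
polynomial maps, Part II: fixed point portraits}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{26} (1993).

\bibitem[Hub93]{hub93} J.~Hubbard, \emph{Local connectivity of Julia sets
and bifurcation loci: three theorems of J.-C.~Yoccoz}, in: Topological
Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem[KvS09]{kvs09} O.~Kozlovski, S.~van Strien, \emph{Local
connectivity and quasi-conformal rigidity of non-renormalizable
polynomials}, Proc. London Math. Soc. \textbf{99} (2009).

\bibitem[Luo]{luo} Y.~Luo, \emph{On geometrically finite degenerations I:
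boundaries of main hyperbolic components}, J. Eur. Math. Soc. (2024).

\bibitem[McM91]{mcm91} C.~McMullen, \emph{Cusps are dense}, Ann. of Math.
\textbf{133} (1991).

\bibitem[McM94a]{mcm94a} C.~McMullen, \emph{Rational maps and
Teichm\"uller space: analogies and open problems}, in: Linear and Complex
Analysis Problem Book 3, Lecture Notes in Math. \textbf{1574}, Springer,
1994.

\bibitem[McM94b]{mcm94b} C.~McMullen, \emph{Complex Dynamics and
Renormalization}, Princeton University Press, 1994.

\bibitem[MS98]{ms98} C.~McMullen, D.~Sullivan, \emph{Quasiconformal
homeomorphisms and dynamics III: the Teichm\"uller space of a holomorphic
dynamical system}, Adv. Math. \textbf{135} (1998).

\bibitem[Mil06]{mil06} J.~Milnor, \emph{Dynamics in One Complex Variable},
3rd ed., Princeton University Press, 2006.

\bibitem[PZ94]{pz94} F.~Przytycki, A.~Zdunik, \emph{Density of periodic
sources in the boundary of a basin of attraction for iteration of
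holomorphic maps: geometric coding trees technique}, Fund. Math.
\textbf{145} (1994).

\bibitem[Roe07]{roe07} P.~Roesch, \emph{Hyperbolic components of
polynomials with a fixed critical point of maximal order}, Ann. Sci.
\'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem[RY22]{ry22} P.~Roesch, Y.~Yin, \emph{Bounded critical Fatou
components are Jordan domains for polynomials}, Sci. China Math.
\textbf{65} (2022).

\bibitem[TY96]{ty96} Tan Lei, Y.~Yin, \emph{Local connectivity of the
Julia set for geometrically finite rational maps}, Sci. China Ser.~A
\textbf{39} (1996).

\bibitem[Thu85]{thu85} W.~Thurston, \emph{On the geometry and dynamics of
iterated rational maps} (1985), in: Complex Dynamics: Families and
Friends, A~K~Peters, 2009.

\bibitem[Wan21]{wan21} Xiaoguang Wang, \emph{Hyperbolic components and
cubic polynomials}, Adv. Math. \textbf{379} (2021).

\bibitem[Wan26]{wan26} Yueyang Wang, \emph{Real laminations of cubic
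polynomials on boundaries of hyperbolic components}, arXiv:2603.06262.

\bibitem[Yoc95]{yoc95} J.-C.~Yoccoz, \emph{Th\'eor\`eme de Siegel, nombres
de Bruno et polyn\^omes quadratiques}, Ast\'erisque \textbf{231} (1995).

\end{thebibliography}

\end{document}
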